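\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\Sph{\mathbb{S}^{N-1}}
\def\eps{\varepsilon}

\begin{document}
\title[Blow-up profiles for non-local parabolic equations]{On the blow-up profiles and blow-up sets of a non-local parabolic equation associated with the fractional Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R11, 35K58, 35B44, 35B53, 35C06}
\keywords{Fractional Laplace operator, self-similar solutions, Liouville theorem, Sobolev exponent, blow-up profile, global and single point blow-up.}

\begin{abstract}
Let $s\in(0,1)$, $N\geq1$ and $m>1$. We study non-negative solutions of $\partial_tu+(-\Delta)^su=u^m$ in $\RR^N$. We show that all bounded backward self-similar profiles are constant if $(N-2s)m\leq N+2s$, and that non-constant profiles exist immediately above this range. For non-negative profiles, this extends the theorem of Giga and Kohn to every order and every dimension. For $m\leq1+2s/N$ we prove that every non-trivial solution blows up like the ordinary differential equation, and we determine its shape. Finally, we show that radially decreasing solutions can blow up only at the origin if and only if $m>(N+4)/(N+2)$. For the remaining exponents, solutions with compactly supported data can blow up at every point of $\RR^N$.
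\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the formation of singularities in the non-local initial value problem
\begin{equation}\label{par}
\begin{cases}
\partial_tu(x,t)+(-\Delta)^su(x,t)=u(x,t)^m & (x,t)\in\RR^N\times(0,T),\\
u(x,0)=u_0(x) & x\in\RR^N.
\end{cases}
\end{equation}
Here $N\geq1$, $0<s<1$, $1<m<\infty$ and $0\leq u_0\in L^\infty(\RR^N)$. The fractional Laplacian of a bounded $C^2$ function $z$ is
\[
Az(x):=(-\Delta)^sz(x)=C_{N,s}\,\mbox{P.V.}\int_{\RR^N}\frac{z(x)-z(y)}{|x-y|^{N+2s}}\,dy,
\]
where $C_{N,s}$ is chosen so that the symbol of $A$ is $|\xi|^{2s}$. We set
\[
\beta:=\frac1{m-1},\qquad\alpha:=2s\beta,\qquad\kappa:=\beta^\beta,
\]
so that $\kappa(T-t)^{-\beta}$ solves $u'=u^m$. Three exponents will play a role:
\[
m_F:=1+\frac{2s}N,\qquad m_S:=\frac{N+2s}{N-2s}\quad(m_S:=\infty\mbox{ if }N\leq2s),\qquad m_G:=\frac{N+4}{N+2}.
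\]

For the equation $\partial_tu+(-\Delta)^s_pu=|u|^{q-2}u$ in a bounded open set, Gal and Warma \cite{GW} constructed local solutions, and they proved that blow-up occurs for $q>p$ up to the Sobolev exponent. Their energy argument gives no information on the shape or the location of the singularity. We address these two questions for $p=2$ and $m=q-1$. We work in the whole space, which is the domain seen after rescaling around an interior point.

The possible shapes are governed first of all by the backward self-similar solutions
\begin{equation}\label{self}
u(x,t)=(-t)^{-\beta}w\big((-t)^{-\frac1{2s}}x\big),\qquad t<0,
\end{equation}
that is, by the equation
\begin{equation}\label{prof}
(-\Delta)^sw+\frac1{2s}\,y\cdot\nabla w+\beta w=w^m\quad\mbox{in }\RR^N.
\end{equation}
For $s=1$, Giga and Kohn \cite{GK} proved that every bounded solution is constant if $m\leq m_S$. Non-constant positive solutions exist for a range of exponents above $m_S$ \cite{BQ,Tr}. The theorem of \cite{GK} underlies the fine description of blow-up for the classical equation (see, e.g., \cite{HV,MZ}). Its proof is a Pohozaev identity, which uses the symmetry of $-\Delta+\frac12y\cdot\nabla$ in a Gaussian $L^2$-space. For $s<1$ the linear part of \eqref{prof} has no such symmetry.

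Much less is known in the fractional case. Sugitani \cite{Su} showed that all non-trivial solutions of \eqref{par} blow up if $m\leq m_F$. Ferreira and de Pablo \cite{FP} proved that $\|u(t)\|_\infty$ is of order $(T-t)^{-\beta}$ if $m<m_F$, or if $u$ increases in time; see also \cite{MT}. The closest work to ours is that of Deng, Sire, Wei and Wu \cite{DSWW}. They adapted the method of \cite{GK} to $s=1/2$ and $N\leq4$, under further restrictions on $m$. Results of Giga--Kohn type have also been obtained for the different operator $(\partial_t-\Delta)^s$, which has a local parabolic extension \cite{GOX,SWWY}. We know of no classification for \eqref{prof} when $s\neq1/2$.

Our first main result (Theorem \ref{theo1}) classifies the bounded non-negative solutions of \eqref{prof} for all $s$, all $N$ and all $m\leq m_S$, and shows that $m_S$ cannot be increased. The classification uses no integral identity. We prove that the function \eqref{self} increases in time by moving spheres centered at the origin. The method of moving spheres is taken from \cite{LZ} and, for the fractional Laplacian, from \cite{CLZ}. However, we weight the inversion with the scaling exponent $\alpha$ instead of the conformal exponent $(N-2s)/2$, as Busca and Man\'asevich \cite{BM} did for local elliptic systems. The fractional Laplacian does not commute with this inversion. The main point (Lemma \ref{key}) is that the resulting non-local error and the drift both have a favorable sign. We then use that, for $s<1$, two space derivatives scale more strongly than one time derivative. This forces $w$ to be convex, hence constant.

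Our second result (Theorem \ref{theo2}) describes blow-up without assuming self-similarity, for all solutions if $m\leq m_F$ and for time-increasing solutions with any $m$. It rests on a differential inequality for the semiconvexity constant of $\log u$ (Lemma \ref{LY}), in the spirit of the matrix Harnack estimate of \cite{Ha} and of the non-local Li--Yau inequality of \cite{WZ}.

Our third result (Theorem \ref{theo3}) concerns the blow-up set. For $s=1$, Friedman and McLeod \cite{FM} proved that radially decreasing solutions in a ball blow up only at the center, for every $m>1$. We find that the analogous statement for \eqref{par} is true exactly when $m>m_G$. This threshold does not depend on $s$. If $m\leq m_G$, the long jumps can carry enough mass out of the singular region to make the solution infinite everywhere.

\noindent\textit{Outline of paper.} Section \ref{ss:sg} collects known facts on the fractional heat semigroup, and Section \ref{ss:main} contains the statements. In Section \ref{sec:aux} we give the a priori estimates, a Liouville theorem for ancient solutions and the reflection lemma. The main results are proved in Section \ref{sec:proof}, and the a priori estimates in the Appendix.

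\section{Outline of results}

\subsection{The fractional heat semigroup}\label{ss:sg}

Let $S(t)=e^{-tA}$ and let $G(x,t)$ be its kernel. We write $f\approx g$ if $f/g$ lies between two positive constants. We have
\begin{equation}\label{kernel}
G(x,t)\approx\frac{t}{(t^{1/2s}+|x|)^{N+2s}},\qquad|D^jG(x,t)|\leq C_j\,t^{-\frac j{2s}}G(x,t).
\end{equation}
The first estimate is due to \cite{BG}. The second follows from it, because $-\frac1{2\pi r}\partial_rG$ is the kernel in dimension $N+2$. Let $P_\sigma=e^{\sigma\Delta}$. Bochner's subordination formulas read
\begin{equation}\label{sub}
S(t)z=\int_0^\infty P_\sigma z\,\mu_t(d\sigma),\qquad Az=\int_0^\infty(z-P_\sigma z)\,\nu(d\sigma).
\end{equation}
Here $\mu_t$ is the probability measure with $\int e^{-\lambda\sigma}\mu_t(d\sigma)=e^{-t\lambda^s}$, and $\nu(d\sigma)=\frac s{\Gamma(1-s)}\sigma^{-1-s}d\sigma$.

We shall use the comparison principle for bounded classical sub- and supersolutions of $\partial_tz+Az=cz$ with $c$ bounded. We also use the inequality $A\Phi(z)\leq\nabla\Phi(z)\cdot Az$ for convex functions $\Phi$ of one or several variables.

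\subsection{Main results}\label{ss:main}

We start with the notion of solution.

\begin{definition}
A \emph{solution} on a time interval is a function $u\geq0$, bounded on $\RR^N$ locally uniformly in time, such that
\[
u(t)=S(t-t_0)u(t_0)+\int_{t_0}^tS(t-t')u(t')^m\,dt'
\]
for all $t_0<t$ in the interval. A \emph{profile} is a non-negative function $w\in C^2(\RR^N)\cap L^\infty(\RR^N)$ which satisfies \eqref{prof}.
\end{definition}

Problem \eqref{par} has a unique solution on a maximal interval $[0,T)$, and this solution is unbounded if $T<\infty$. Solutions are smooth after the initial time (Lemma \ref{reg}). By the comparison principle, $w$ is a profile if and only if \eqref{self} is a solution on $(-\infty,0)$.

\begin{theorem}\label{theo1}
Let $N\geq1$, $0<s<1$ and $1<m<\infty$.
\begin{enumerate}
\item[(a)] If $m\leq m_S$, then the only profiles are $w\equiv0$ and $w\equiv\kappa$.
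\item[(b)] If $N>2s$, then there is $\delta>0$ such that for every $m\in(m_S,m_S+\delta)$ there exists a radial profile with $0<w(y)\leq C(1+|y|)^{-\alpha}$.
\end{enumerate}
\end{theorem}

No symmetry or decay is assumed in part (a). Next we consider solutions of \eqref{par} with $u_0\not\equiv0$ under one of the following hypotheses.
\begin{enumerate}
\item[(H1)] $m\leq m_F$.
\item[(H2)] $u_0(x)\leq C(1+|x|)^{-N-2s}$ and $u$ is non-decreasing in $t$.
\end{enumerate}
Hypothesis (H2) does not restrict $m$. It holds for $u_0=L\chi$ if $0\leq\chi\in C_c^2(\RR^N)$, $\chi\not\equiv0$, and $L$ is large. Indeed, $A\chi<0$ where $\chi=0$, so that $Au_0\leq u_0^m$ for large $L$.

\begin{theorem}\label{theo2}
Let $u_0\not\equiv0$ and assume {\rm(H1)} or {\rm(H2)}. Then $T<\infty$ and the following hold.
\begin{enumerate}
\item[(a)] For $T/2\leq t<T$,
\[
\kappa\leq(T-t)^\beta\|u(t)\|_\infty\leq\kappa+C(T-t)^{1-s},\qquad|\nabla u|\leq C(T-t)^{-\frac12}u.
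\]
\item[(b)] For every $x\in\RR^N$, $(T-t)^\beta u(x,t)$ tends to $0$ or to $\kappa$ as $t\to T$. If $u_0$ vanishes at infinity, the set $\Sigma$ of points where the limit is $\kappa$ is compact and non-empty.
\item[(c)] At every point $x_0$ where the limit is $\kappa$, there is a symmetric matrix $M\geq0$ such that, locally uniformly in $z\in\RR^N$,
\[
\lim_{t\to T}(T-t)^\beta u\big(x_0+z\sqrt{T-t},\,t\big)=(m-1+Mz\cdot z)^{-\beta}.
\]
\end{enumerate}
\end{theorem}

The length scale in (c) is larger than the self-similar scale $(T-t)^{1/2s}$. It also lacks the logarithmic factor which is present for $s=1$ \cite{HV}. The last main result deals with the blow-up set.

\begin{theorem}\label{theo3}
Let $u_0\not\equiv0$ vanish at infinity.
\begin{enumerate}
\item[(a)] Let $m\leq m_G$ and assume {\rm(H1)} or {\rm(H2)}. Then $u(x,t)\to\infty$ as $t\to T$, locally uniformly in $x\in\RR^N$.
\item[(b)] Let $m>m_G$, let $u_0$ be radial and non-increasing in $|x|$, and let $T<\infty$. Then $u(x,t)\leq C(1+|x|^{-N-2})$ for all $t<T$. Thus the origin is the only blow-up point.
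\end{enumerate}
\end{theorem}

\begin{remark}
There are radially non-increasing data which satisfy (H2). Hence the condition $m>m_G$ in (b) is sharp for every $s$ and $N$. If $s\geq N/(N+2)$, then $m_G\leq m_F$. In that case all non-trivial data vanishing at infinity lead to blow-up everywhere if and only if $m\leq m_G$. For small $s$, some hypothesis is needed in (a). Indeed, if $s<N/(2N+6)$ then $m_S<m_G$, and the profiles of Theorem \ref{theo1}(b) give solutions which blow up at one point only.
\end{remark}

\begin{remark}
Theorem \ref{theo1}(a) covers the whole range $m\leq m_S$. For $m_F<m\leq m_S$, however, we do not prove that a solution which is not monotone in time is asymptotically self-similar. We also do not treat sign-changing solutions, boundary blow-up, or the case $p>2$ of \cite{GW}.
\end{remark}

\section{Auxiliary results}\label{sec:aux}

\subsection{A priori estimates}

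The two lemmas of this subsection are proved in the Appendix. The first bounds the derivatives of a solution by the solution itself.

\begin{lemma}\label{reg}
Let $u\not\equiv0$ be a solution on $[0,t_1]$ with $u\leq K$, and let $0<t_0<t_1$. Then $u$ is positive and smooth for $t>0$, it satisfies the equation pointwise, and
\[
|\partial_t^iD^ju|\leq Cu\quad\mbox{in }\RR^N\times[t_0,t_1],
\]
where $C=C(N,s,m,i,j,t_0,t_1,K)$.
\end{lemma}

By scaling, if $\tau>0$ and $u\leq K\tau^{-\beta}$ on $[t-\tau,t]$, then
\begin{equation}\label{scaled}
|\partial_t^iD^ju(\cdot,t)|\leq C(N,s,m,i,j,K)\,\tau^{-i-\frac j{2s}}u(\cdot,t).
\end{equation}
For a positive solution we define
\[
V(t):=\|u(t)\|_\infty^{m-1},\quad k(t):=\sup_{x\in\RR^N,\,|e|=1}\big(-\partial_{ee}\log u(x,t)\big),\quad a(t):=\frac{\Gamma(\frac N2+s)}{\Gamma(\frac N2)}(2k(t))^s.
\]
Here $k\geq0$, because $\log u$ is bounded above. By Lemma \ref{reg}, $V$ and $k$ are locally Lipschitz after the initial time.

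\begin{lemma}\label{LY}
For a.e. $t$,
\begin{equation}\label{ode}
k'\leq\Big((m-1)V-\frac{2s}Na\Big)k,\qquad(m-1)V(V-a)\leq V'\leq(m-1)V^2.
\end{equation}
In particular, $k/V$ is non-increasing if $m\leq m_F$.
\end{lemma}

\subsection{Ancient solutions}

The next result is a non-local counterpart of the Liouville theorem of Merle and Zaag \cite{MZ}. For $s=1$, profiles with $\partial_tu>0$ were studied in \cite{CH}.

\begin{proposition}\label{anc}
Let $u$ be a solution on $(-\infty,0)$ with $u\leq K|t|^{-\beta}$. If $m\leq m_F$, or if $\partial_tu\geq0$, then $u$ does not depend on $x$.
\end{proposition}

\begin{proof}
We may assume that $u>0$. Estimate \eqref{scaled} holds with $\tau=|t|$.

Let $m\leq m_F$. Then $k(t)\leq C|t|^{-1/s}$, while $V'\leq(m-1)V^2$ gives $V(t)\geq c/|t|$ for $t\leq-1$. Thus $k/V\to0$ as $t\to-\infty$, and $k\equiv0$ by Lemma \ref{LY}. So $\log u(t)$ is convex and bounded above, hence constant.

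Now let $\partial_tu\geq0$, and define $\delta$ by $m\delta^{m-1}=\beta$. We claim that there is $c>0$ such that
\begin{equation}\label{speed}
\partial_tu(x,t)\geq c|t|^{-\beta-1}\quad\mbox{whenever}\quad u(x,t)\geq\delta|t|^{-\beta}.
\end{equation}
By scaling it suffices to take $t=-1$. Choose $L>1$ with $KL^{-\beta}\leq\delta/2$. The function $\partial_tu$ is a non-negative solution of
\begin{equation}\label{lin}
\partial_tz+Az=mu^{m-1}z,
\end{equation}
and the potential lies in $[0,mK^{m-1}]$ for $t\leq-1$. By comparison and \eqref{kernel}, for $-L\leq t\leq-1$,
\[
\partial_tu(t)\leq CS(t+2L)\partial_tu(-2L)\leq CS(2L-1)\partial_tu(-2L)\leq C\partial_tu(-1).
\]
Hence $\delta/2\leq u(x,-1)-u(x,-L)\leq CL\,\partial_tu(x,-1)$, which proves \eqref{speed}.

Fix $t_1<0$ and a unit vector $e$, and set
\[
\chi:=-\partial_{ee}u-C_1|t_1|^{1-\frac1s}\partial_tu.
\]
Differentiating the equation, we get
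\[
\partial_t\chi+A\chi=mu^{m-1}\chi-m(m-1)u^{m-2}(\partial_eu)^2\leq mu^{m-1}\chi.
\]
We have $|\partial_{ee}u|\leq C|t|^{-\beta-1/s}$ and $1-1/s<0$. By \eqref{speed}, we can choose $C_1$ independent of $t_1$ so that $\chi\leq0$ wherever $t\leq t_1$ and $u\geq\delta|t|^{-\beta}$. It follows that $\partial_t\chi+A\chi\leq\beta|t|^{-1}\chi_+$ for $t\leq t_1$. Gronwall's lemma gives
\[
\|\chi_+(t_1)\|_\infty\leq|t/t_1|^\beta\|\chi_+(t)\|_\infty\leq C|t_1|^{-\beta}|t|^{-\frac1s}\to0\quad\mbox{as }t\to-\infty.
\]
So $\chi(t_1)\leq0$, and by comparison $\chi\leq0$ on $[t_1,0)$. Letting $t_1\to-\infty$, we obtain $\partial_{ee}u\geq0$. Thus $u(t)$ is convex and bounded, hence constant.
\end{proof}

\subsection{The profile equation on the cylinder}

For a function $z$ on $\RR^N$ we write
\[
\widehat z(\xi,\omega):=e^{\alpha\xi}z(e^\xi\omega),\qquad(\xi,\omega)\in\RR\times\Sph.
\]
For $h\in\RR$ and $\omega,\omega'\in\Sph$ we put
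\[
\Theta:=2\cosh h-2\,\omega\cdot\omega',\qquad J(h):=C_{N,s}\Theta^{-\frac{N+2s}2},\qquad J_\delta:=J\,\mathbf 1_{\{\Theta>\delta^2\}},
\]
leaving the angular variables implicit. The kernel $J$ is even in $h$ and strictly decreasing in $|h|$. We also set
\[
\gamma:=\alpha-\frac{N-2s}2,\qquad\mbox{so that}\qquad\gamma\geq0\iff m\leq m_S.
\]
If $y=e^\xi\omega$ and $y'=e^{\xi+h}\omega'$, then $|y-y'|^2=e^{2\xi+h}\Theta$. For $z\in C^2\cap L^\infty$, this change of variables gives $e^{(\alpha+2s)\xi}Az(e^\xi\omega)=\mathcal A\widehat z(\xi,\omega)$, where
\begin{equation}\label{cyl}
\mathcal A\widehat z(\xi,\omega):=\lim_{\delta\downarrow0}\Big(C_\delta\,\widehat z(\xi,\omega)-\int_{\Sph}\int_{\RR}e^{-\gamma h}J_\delta(h)\,\widehat z(\xi+h,\omega')\,dh\,d\omega'\Big).
\end{equation}
The constant $C_\delta=\iint e^{(N-2s)h/2}J_\delta\,dh\,d\omega'$ is finite and independent of $(\xi,\omega)$. The truncation in \eqref{cyl} gives the usual principal value. Indeed, the removed set $\{|y-y'|^2\leq\delta^2|y||y'|\}$ differs from the ball $B(y,\delta|y|)$ by a set of measure $O(\delta^{N+1})$, on which the integrand defining $Az(y)$ is $O(\delta^{1-N-2s})$.

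Let $w$ be a profile, $v:=\widehat w$ and $b(\xi):=e^{2s\xi}/(2s)$. Then \eqref{prof} becomes
\begin{equation}\label{eqv}
\mathcal Av+b(\xi)\partial_\xi v=v^m.
\end{equation}
With $u$ as in \eqref{self}, the function $\psi:=y\cdot\nabla w+\alpha w=2s\,\partial_tu(\cdot,-1)$ is smooth and bounded, and $\varphi:=\partial_\xi v=\widehat\psi$. Since $\partial_tu$ solves \eqref{lin},
\begin{equation}\label{eqphi}
\mathcal A\varphi+b(\xi)\partial_\xi\varphi+b'(\xi)\varphi=mv^{m-1}\varphi.
\end{equation}

\begin{lemma}\label{key}
Let $m\leq m_S$ and $\lambda\in\RR$. Assume that $\varphi\geq0$ for $\xi\leq\lambda$, and that
\[
z(h,\omega):=v(\lambda+h,\omega)-v(\lambda-h,\omega),\qquad h\geq0,
\]
is non-negative and not identically zero. Then $z>0$ for $h>0$, and $\varphi(\lambda,\cdot)>0$.
\end{lemma}

\begin{proof}
The operator $\mathcal A$ commutes with translations in $\xi$, and we shall only use that $b>0$. So we may take $\lambda=0$.

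Suppose that $z(h_0,\omega_0)=0$ with $h_0>0$. Then $\partial_hz(h_0,\omega_0)=0$, that is, $\varphi(h_0,\omega_0)=-\varphi(-h_0,\omega_0)$. By \eqref{eqv},
\begin{equation}\label{drift}
\mathcal Av(h_0,\omega_0)-\mathcal Av(-h_0,\omega_0)=\big(b(h_0)+b(-h_0)\big)\varphi(-h_0,\omega_0)\geq0.
\end{equation}
We now compute the left-hand side from \eqref{cyl}. The terms containing $C_\delta$ cancel. We write $v=\overline v+z\mathbf 1_{\{\xi>0\}}$, where $\overline v(\xi,\omega):=v(-|\xi|,\omega)$. Since $\overline v$ and $J_\delta$ are even, the left-hand side of \eqref{drift} equals $-\lim_{\delta\downarrow0}(I^1_\delta+I^2_\delta)$, where
\begin{align*}
I^1_\delta&=\int_{\Sph}\int_0^\infty2\sinh(\gamma h)J_\delta(h)\big[\overline v(h_0-h,\omega')-\overline v(h_0+h,\omega')\big]\,dh\,d\omega',\\
I^2_\delta&=\int_{\Sph}\int_0^\infty z(h,\omega')\big[e^{-\gamma(h-h_0)}J_\delta(h-h_0)-e^{-\gamma(h+h_0)}J_\delta(h+h_0)\big]\,dh\,d\omega'.
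\end{align*}
The function $\overline v$ is non-increasing in $|\xi|$ and $\gamma\geq0$, so $I^1_\delta\geq0$. For small $\delta$ the truncation does not affect the second term of $I^2_\delta$. By monotone convergence, $I^2_\delta$ tends to the same integral with $J$ in place of $J_\delta$. This integral is strictly positive, since $J(h-h_0)>J(h+h_0)$, $\gamma\geq0$ and $z\not\equiv0$. This contradicts \eqref{drift}.

Suppose next that $\varphi(0,\omega_0)=0$. As $\varphi\geq0$ for $\xi\leq0$, we have $\partial_\xi\varphi(0,\omega_0)\leq0$. Thus $\mathcal A\varphi(0,\omega_0)\geq0$ by \eqref{eqphi}. On the other hand, $\partial_hz(h,\cdot)=\varphi(h,\cdot)+\varphi(-h,\cdot)$, so that for $h>0$
\[
e^{-\gamma h}\varphi(h,\cdot)+e^{\gamma h}\varphi(-h,\cdot)\geq e^{-\gamma h}\partial_hz(h,\cdot).
\]
Near $(0,\omega_0)$ we have $\partial_hz=2\varphi(0,\omega')+O(h^2)=O(\Theta)$, because $\omega_0$ is a zero of the smooth non-negative function $\varphi(0,\cdot)$. Hence also $z=O(h\Theta)$. For large $h$ we have $|z|+|\partial_hz|\leq Ce^{\alpha h}$ and $e^{-\gamma h}J\leq Ce^{-(\alpha+2s)h}$. We can therefore let $\delta\downarrow0$ and integrate by parts in $h$ without boundary terms:
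\begin{align*}
-\mathcal A\varphi(0,\omega_0)&\geq\int_{\Sph}\int_0^\infty e^{-\gamma h}J(h)\,\partial_hz\,dh\,d\omega'\\
&=-\int_{\Sph}\int_0^\infty z\,\partial_h\big(e^{-\gamma h}J(h)\big)\,dh\,d\omega'>0.
\end{align*}
This is again a contradiction.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of Theorem \protect\ref{theo1}(a)}

Let $w\not\equiv0$ be a profile, let $u$ be given by \eqref{self}, and let $v=\widehat w$. By Lemma \ref{reg}, $w>0$. We say that $\lambda\in\RR$ is \emph{admissible} if
\[
v(\lambda+h,\omega)\geq v(\lambda-h,\omega)\quad\mbox{for all }h\geq0,\ \omega\in\Sph.
\]

\noindent\textbf{Step 1 (Behavior at the two ends).} Since $w(0)>0$, there is $\xi_0<0$ such that $\partial_\xi v>0$ for $\xi\leq\xi_0$. For $\xi\geq0$ and $t=-e^{-2s\xi}\in[-1,0)$ we have
\[
v(\xi,\omega)=u(\omega,t)\geq(S(t+1)w)(\omega).
\]
The last expression is continuous and positive on $\Sph\times[-1,0]$. Hence
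\begin{equation}\label{ends}
v\geq c>0\ \mbox{ for }\xi\geq\xi_0,\qquad v\leq\|w\|_\infty e^{\alpha\xi}\ \mbox{ for all }\xi.
\end{equation}
It follows that every sufficiently negative $\lambda$ is admissible. Indeed, we use the monotonicity of $v$ if $\lambda+h\leq\xi_0$, and \eqref{ends} otherwise.\medskip

\noindent\textbf{Step 2 (Moving the sphere).} Let $\overline\lambda$ be the infimum of the numbers which are not admissible, and suppose that $\overline\lambda<\infty$. By continuity every $\lambda\leq\overline\lambda$ is admissible. In particular $\partial_\xi v\geq0$ for $\xi\leq\overline\lambda$. By \eqref{ends}, $v$ is not symmetric about $\overline\lambda$. So Lemma \ref{key} applies with $\lambda=\overline\lambda$.

There are $\lambda_n\to\overline\lambda$, $h_n>0$ and $\omega_n\in\Sph$ with
\[
v(\lambda_n+h_n,\omega_n)<v(\lambda_n-h_n,\omega_n).
\]
The sequence $h_n$ is bounded by \eqref{ends}, so we may assume that $(h_n,\omega_n)\to(h_0,\omega_0)$. If $h_0>0$, then $z(h_0,\omega_0)\leq0$. If $h_0=0$, then $\partial_\xi v(\overline\lambda,\omega_0)\leq0$. Both are excluded by Lemma \ref{key}. Hence every real number is admissible.\medskip

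\noindent\textbf{Step 3 (Conclusion).} By Step 2, $\partial_\xi v\geq0$ everywhere. This means that $y\cdot\nabla w+\alpha w\geq0$, that is, $\partial_tu\geq0$. By Proposition \ref{anc}, $w$ is constant, and \eqref{prof} gives $w\equiv\kappa$.\qed

\subsection{Proof of Theorem \protect\ref{theo1}(b)}

We perturb the critical bubble by a Lyapunov--Schmidt reduction. Part (a) will determine the direction in which the solutions branch off.

Let $\alpha_S=(N-2s)/2$ and let $I=\int_0^\infty S(t)\,dt$ be the Riesz potential. Let $Q=c_0(1+|y|^2)^{-\alpha_S}$ with $c_0>0$ such that $Q=I(Q^{m_S})$. Put
\[
Z:=y\cdot\nabla Q+\alpha_SQ,\qquad\mathcal K\phi:=m_SI(Q^{m_S-1}\phi),\qquad\ell(\phi):=\int_{\RR^N}Q^{m_S-1}Z\phi\,dy.
\]
Then $\mathcal KZ=Z$, $\ell\circ\mathcal K=\ell$ and $\ell(Z)>0$. By \cite{DDS}, every bounded solution of $A\phi=m_SQ^{m_S-1}\phi$ is a linear combination of $Z,\partial_1Q,\dots,\partial_NQ$.

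Let $X_r$ be the space of continuous radial functions with finite norm $\|\phi\|_r:=\sup(1+|y|)^r|\phi(y)|$. We fix $\eta=\frac14\min\{s,\alpha_S\}$ and take $m$ so close to $m_S$ that $|\alpha-\alpha_S|\leq\eta$. The constants below are uniform for such $m$. By \eqref{kernel},
\begin{equation}\label{decay}
|S(t)f(y)|\leq C\|f\|_r\big(1+|y|+t^{\frac1{2s}}\big)^{-r},\qquad0<r<N.
\end{equation}
Consequently $I:X_{r+2s}\to X_r$ is bounded for $0<r<N-2s$.\medskip

\noindent\textbf{Step 1 (The limit operator).} The operator $\mathcal K$ maps the unit ball of $X_{\alpha_S-\eta}$ to a bounded equicontinuous subset of $X_{\alpha_S+\eta}$. So it is compact on $X_{\alpha_S-\eta}$. Set
\[
\mathcal M\phi:=\phi-\mathcal K\phi+\ell(\phi)Z.
\]
If $\mathcal M\phi=0$, then applying $\ell$ gives $\ell(\phi)=0$. Thus $\phi=\mathcal K\phi$ is a multiple of $Z$, and so $\phi=0$. By the Fredholm alternative, $\mathcal M$ is invertible on $X_{\alpha_S-\eta}$. The identity $\mathcal M^{-1}=\mathrm{Id}+(\mathcal K-Z\ell)\mathcal M^{-1}$ shows that $\mathcal M^{-1}$ is bounded on $X_\alpha$, uniformly in $m$.\medskip

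\noindent\textbf{Step 2 (The operator with drift).} For $\theta\geq1$ and $\eps\geq0$ let
\[
f_\theta(y):=\theta^{-\beta-1}f(\theta^{-\frac1{2s}}y),\qquad\mathcal Rf:=\int_0^\infty S(t)f_{1+\eps t}\,dt.
\]
For $r\geq0$ we have $\|f_\theta\|_{\alpha+2s+r}\leq\theta^{r/2s}\|f\|_{\alpha+2s+r}$. By \eqref{decay} and \eqref{kernel}, $\mathcal R$ maps the unit ball of $X_{\alpha+2s}$ to a bounded equicontinuous subset of $X_\alpha$, uniformly in $\eps$. We claim that
\begin{equation}\label{conv}
\sup\big\{\|\mathcal Rf-If\|_\alpha:\ \|f\|_{\alpha+2s+\eta}\leq1\big\}\to0\quad\mbox{as }\eps\to0,
\end{equation}
uniformly in $m$. By \eqref{decay}, the times $t\geq L$ contribute to $|\mathcal Rf(y)|+|If(y)|$ at most
\[
C\int_L^\infty\frac{1+(\eps t)^{\eta/2s}}{(1+|y|+t^{1/2s})^{\alpha+2s+\eta}}\,dt\leq C\big(L^{-\frac\eta{2s}}+\eps^{\frac\eta{2s}}\big)(1+|y|)^{-\alpha}.
\]
The times $t\leq L$ contribute at most $CL(1+|y|)^{-\alpha-2s}$, which is negligible for large $|y|$. For bounded $y$ we use
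\[
|S(t)(f_\theta-f)(y)|\leq\int_{\RR^N}\big|\theta^{\frac N{2s}-\beta-1}G(y-\theta^{\frac1{2s}}y',t)-G(y-y',t)\big|\,dy'.
\]
The right-hand side is at most $2$. For fixed $t>0$ it tends to $0$ as $\theta\to1$, locally uniformly in $y$. This proves \eqref{conv}.\medskip

\noindent\textbf{Step 3 (Reduction to one equation).} We solve
\begin{equation}\label{LS}
\mathcal M\phi=\mathcal N(\phi):=\mathcal R(|Q+\phi|^m)-Q-\mathcal K\phi
\end{equation}
in the ball $\|\phi\|_\alpha\leq\varrho$. Near $m_S$ the map $m\mapsto Q^m$ is differentiable with values in $X_N$. So \eqref{conv} gives $\|\mathcal N(0)\|_\alpha\to0$ as $(\eps,m)\to(0,m_S)$. Let $g_m$ be the derivative of $z\mapsto|z|^m$. Since $\alpha(m-1)=2s$, for $\varrho\leq1$ we have
\[
\|g_m(Q+\phi)-g_m(Q)\|_{2s}\leq C\varrho^{\min\{1,m-1\}}.
\]
Moreover, $g_m(Q)\to g_{m_S}(Q)$ in $X_{2s}$ as $m\to m_S$, and $g_{m_S}(Q)\in X_{4s}$. Together with \eqref{conv}, this shows that the Lipschitz constant of $\mathcal N$ on the ball tends to $0$ as $(\varrho,\eps,m)\to(0,0,m_S)$.

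We fix a small $\varrho<Q(0)$. By the contraction principle there is $\eps_1>0$ such that, for $0\leq\eps\leq\eps_1$ and $|m-m_S|\leq\eps_1$, equation \eqref{LS} has a unique solution $\phi$ in the ball. It satisfies $\|\phi\|_\alpha\leq C\|\mathcal N(0)\|_\alpha$. Along a convergent sequence of parameters the solutions are equicontinuous, and every locally uniform limit solves \eqref{LS} by dominated convergence. By uniqueness, $c(\eps,m):=\ell(\phi)$ is therefore continuous.

Suppose that $\eps>0$ and $c(\eps,m)=0$. Then $W:=Q+\phi\not\equiv0$ satisfies $W=\mathcal R(|W|^m)>0$. The function
\[
u(x,t):=(1-\eps t)^{-\beta}W\big((1-\eps t)^{-\frac1{2s}}x\big)
\]
satisfies $u(t)=\int_{-\infty}^tS(t-t')u(t')^m\,dt'$ at $t=0$, and by scaling for all $t<1/\eps$. Thus $w(y):=\eps^{-\beta}W(\eps^{-1/2s}y)$ is a profile with the required properties.\medskip

\noindent\textbf{Step 4 (The sign of $c$).} For $\eps=0$ we have $\mathcal N(0)=I(Q^m-Q^{m_S})$. Hence $\|\phi\|_\alpha=O(|m-m_S|)$ and $\mathcal N(\phi)=\mathcal N(0)+o(|m-m_S|)$. We apply $\ell$ to \eqref{LS}. Using $\ell(If)=m_S^{-1}\int fZ$ and $\alpha_S=N/(m_S+1)$, we find
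\[
\ell(Z)\,c(0,m)=\frac N{m_S}\Big(\frac1{m_S+1}-\frac1{m+1}\Big)\int_{\RR^N}Q^{m+1}dy+o(|m-m_S|).
\]
So $c(0,m)$ has the sign of $m-m_S$ for $m$ near $m_S$. By part (a) and Step 3, $c$ has no zero with $\eps>0$ and $m\leq m_S$. By continuity it is negative on that connected set. Hence there is $\delta>0$ such that $c(\eps_1,m)<0<c(0,m)$ for $m_S<m<m_S+\delta$. For each such $m$, the function $c(\cdot,m)$ has a zero in $(0,\eps_1)$.\qed

\subsection{Proof of Theorem \protect\ref{theo2}}

Once $T$ is known to be finite, we write $\tau=T-t$ and consider $t\geq T/2$. The constants may depend on $u$.\medskip

\noindent\textbf{Step 1 (Semiconvexity).} We show that $T<\infty$ and
\begin{equation}\label{kV}
k\leq CV.
\end{equation}
Under (H1) this follows from \cite{Su} and Lemma \ref{LY}. We note that whenever $T<\infty$, the inequality $V'\leq(m-1)V^2$ gives $V\geq\beta/\tau$.

Assume (H2) and fix $t_0\in(0,T)$. Then $u(t_0)\leq CS(t_0)u_0\leq C(1+|x|)^{-N-2s}$. The integral of $u(t)$ is finite and strictly increasing, so $\partial_tu(t')\not\equiv0$ for some $t'\in(0,t_0)$. Thus
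\[
\partial_tu(t_0)\geq S(t_0-t')\partial_tu(t')\geq c(1+|x|)^{-N-2s}\geq c'u(t_0).
\]
The function $u^m$ is a subsolution of \eqref{lin}. So is $F:=-\partial_{ee}u+(\partial_eu)^2/u=-u\,\partial_{ee}\log u$, because the convexity of $(u,p)\mapsto p^2/u$ gives
\[
\partial_tF+AF\leq mu^{m-1}F-(m-1)^2u^{m-2}(\partial_eu)^2.
\]
By Lemma \ref{reg} and comparison, $u^m\leq C\partial_tu$ and $F\leq C\partial_tu$ for $t\geq t_0$. The first inequality gives $T<\infty$ and $u\leq C\tau^{-\beta}$. Then $\partial_tu\leq Cu/\tau$ by \eqref{scaled}. The second inequality now gives $k\leq C/\tau\leq CV$.\medskip

\noindent\textbf{Step 2 (Derivative estimates).} By \eqref{kV}, $a/V\leq CV^{s-1}\leq C\tau^{1-s}$. We integrate $(1/V)'\leq-(m-1)(1-a/V)$ from $t$ to $T$ and obtain
\begin{equation}\label{rate}
\tau^{-1}\leq(m-1)V\leq\tau^{-1}+C\tau^{-s}.
\end{equation}
Let $z$ be a space derivative of $u$ of order $j$, and let $n_j(t)$ be the largest of the norms $\|z(t)/u(t)\|_\infty$ among such derivatives. We write $\partial_tz+Az=u^{m-1}z+F_z$. Comparison with time-dependent multiples of $u$ gives
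\[
\|z(t)/u(t)\|_\infty\leq n_j(T/2)+\int_{T/2}^t\|F_z/u\|_\infty\,dt'.
\]
For $j=1$ we have $F_z=(m-1)u^{m-1}z$. The definition of $k$ and Taylor's formula give $|\nabla\log u|^2\leq2k\log(\|u\|_\infty/u)$. Hence $|F_z|/u\leq CV\sqrt k\leq C\tau^{-3/2}$, and $n_1\leq C\tau^{-1/2}$. Together with \eqref{rate} this proves (a).

We claim that $n_j\leq C_{j,\eta}\tau^{-j/2-\eta}$ for all $j\geq1$ and $\eta>0$. If this holds for the orders below $j\geq2$, then the chain rule gives
\[
|F_z|/u\leq(m-1)Vn_j+C\tau^{-1-\frac j2-\eta}.
\]
By \eqref{rate}, $\exp\int_{t'}^t(m-1)V\leq C(T-t')/\tau$, and the claim follows from Gronwall's lemma. Since $\|Az\|_\infty\leq C\|z\|_\infty^{1-s}\|D^2z\|_\infty^s$, we conclude that
\begin{equation}\label{small}
\|D^jAu(t)\|_\infty\leq C_j\tau^{-\beta-1-\frac j2+\theta},\qquad j\geq0,\quad\theta:=\frac{1-s}2.
\end{equation}

\noindent\textbf{Step 3 (Pointwise limits).} Let $\zeta:=\tau^\beta u(x,t)$. By \eqref{small},
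\[
\tau\,\partial_t\zeta=\zeta^m-\beta\zeta+O(\tau^\theta),
\]
uniformly in $x$. Thus for each $\delta\in(0,\kappa/2]$ and $t$ close to $T$, we have $\tau\partial_t\zeta\leq-c_\delta<0$ wherever $\delta\leq\zeta\leq\kappa-\delta$. Hence $\liminf\zeta<\kappa$ implies $\zeta\to0$. Otherwise $\zeta\to\kappa$, by (a). Moreover, for $t$ close to $T$ the sets $\{x:\zeta\geq\kappa/2\}$ are non-empty and decrease to $\Sigma$. If $u_0$ vanishes at infinity, so does $u(t)$, and these sets are compact. This proves (b).\medskip

\noindent\textbf{Step 4 (The profile).} Suppose that $\tau^\beta u(x_0,t)\to\kappa$. Let $L>0$ and $\Pi:=\{(x,t):|x-x_0|\leq L\sqrt\tau\}$. By (a), $u\approx\tau^{-\beta}$ in $\Pi$. The function $U:=u^{1-m}$ satisfies $\partial_tU=(m-1)(u^{-m}Au-1)$. By Step 2,
\begin{equation}\label{Ut}
|\partial_t\nabla U|\leq C\tau^{\theta-\frac12},\qquad|\partial_tD^2U|\leq C\tau^{\theta-1}\qquad\mbox{in }\Pi.
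\end{equation}
Thus $D^2U(x_0,t)$ has a limit $2M$ as $t\to T$. If $(x,t)\in\Pi$ and $t'<t$, then $\{x\}\times[t',t]\subset\Pi$, so
\[
|D^2U(x,t)-D^2U(x,t')|\leq C(T-t')^\theta.
\]
We let $t\to T$ and then $t'\to T$. It follows that $D^2U\to2M$ uniformly in $\Pi$ as $t\to T$.

By (a), $|\nabla U(x_0,t)|\leq C\sqrt\tau\to0$. Integrating the first estimate of \eqref{Ut} from $t$ to $T$ improves this to $|\nabla U(x_0,t)|\leq C\tau^{1/2+\theta}$. Finally, $U(x_0,t)/\tau\to\kappa^{1-m}=m-1$. Taylor's formula gives
\[
\tau^{-1}U(x_0+z\sqrt\tau,t)\to m-1+Mz\cdot z
\]
uniformly for $|z|\leq L$. Since $U>0$ and $L$ is arbitrary, $M\geq0$. This proves (c).\qed

\subsection{Proof of Theorem \protect\ref{theo3}}

Step 1 proves part (a). Steps 2--4 prove part (b) by means of a non-local version of the auxiliary function of \cite{FM}.\medskip

\noindent\textbf{Step 1 (Global blow-up).} By Theorem \ref{theo2} there is $x_0\in\Sigma$, and $u(y,t')\geq c(T-t')^{-\beta}$ for $|y-x_0|^2\leq T-t'\leq T/2$. Duhamel's formula and \eqref{kernel} give
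\[
u(x,t)\geq\frac c{(1+|x|)^{N+2s}}\int_{T/2}^t(t-t')(T-t')^{\frac N2-\beta-1}\,dt'.
\]
As $t\to T$, the integral increases to $\int_{T/2}^T(T-t')^{N/2-\beta}dt'$. This is infinite, because $m\leq m_G$ means that $\beta\geq1+N/2$.\medskip

\noindent\textbf{Step 2 (The auxiliary function).} Let $m>m_G$ and put $g:=2/(N+2)$, so that $m_G=1+g$. In the rest of the proof, $c$ and $C$ depend only on $N,s,m$. The solution is radial and non-increasing in $r=|x|$. It vanishes at infinity, locally uniformly in $t\in(0,T)$. The function $\phi:=-\partial_ru/r\geq0$ is smooth and radial, with bounded derivatives.

Let $\widetilde P_\sigma$ be the heat semigroup of $\RR^{N+2}$, acting on functions of $r$. For radial $z$ we have $P_\sigma(x_1z)=x_1\widetilde P_\sigma z$. We also have $P_\sigma(x_1u)=x_1P_\sigma u+2\sigma P_\sigma\partial_1u$ and $\partial_1u=-x_1\phi$. These identities and \eqref{sub} give
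\begin{equation}\label{lift}
P_\sigma u=\widetilde P_\sigma u+2\sigma\widetilde P_\sigma\phi,\qquad\partial_t\phi=mu^{m-1}\phi+\int_0^\infty(\widetilde P_\sigma\phi-\phi)\,\nu(d\sigma).
\end{equation}
At a zero of $\phi$ we would have $\partial_t\phi=0$ and a positive integral. Hence $\phi>0$.

Let $C_*=C_*(N,s,m)$ be the constant fixed in Step 4. Let $t_0\in(0,T)$, with $T-t_0\leq1$, be the time fixed in Step 3. We choose $R\geq1$ so large that $\phi>R^{-2}(u^{1+g}-1)$ at time $t_0$, and we define
\begin{gather*}
Y(t):=\int_{\RR^N}G(x,R^{2s}+T-t)\,u(x,t)\,dx,\\
\eps(t):=R^{-2}\exp\Big(-C_*\int_{t_0}^t(1+Y)\,dt'\Big),\qquad F:=\phi-\eps u^{1+g}+R^{-2}.
\end{gather*}
Let $[t_0,T')$, with $T'\leq T$, be the largest interval on which $F>0$ everywhere and $\eps>R^{-2}/2$. Since $F>0$ wherever $u\leq1$, compactness gives $T'>t_0$. We shall prove that $T'=T$.\medskip

\noindent\textbf{Step 3 (The mass estimate).} Let $t_0\leq t<T'$. On $E:=\{x:u(x,t)>4\}$ we have $\phi\geq R^{-2}u^{1+g}/4$, that is, $\partial_r(u^{-g})\geq gr/(4R^2)$. Hence
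\begin{equation}\label{point}
u(x,t)\leq\max\big\{4,\;C(R/|x|)^{N+2}\big\}.
\end{equation}
Thus $E\subset B(0,CR)$, and on this ball $G(\cdot,R^{2s}+T-t)\approx R^{-N}$. Since $Y'=\int Gu^m\,dx$, we get
\begin{equation}\label{mass}
\int_Eu\,dx\leq CR^NY,\qquad\int_Eu^m\,dx\leq CR^NY'.
\end{equation}
For $\varrho>0$ we use H\"older's inequality on $E\cap B(0,\varrho R)$ and \eqref{point} on the rest of $E$. This gives
\[
Y\leq4+C\varrho^{\frac{N(m-1)}m}(Y')^{\frac1m}+C\varrho^{-2}.
\]
If $Y\geq8$, we choose $\varrho$ so that the last term equals $Y/4$. We obtain
\[
Y'\geq cY^{1+\theta},\qquad\theta:=\frac{(m-1)(N+2)}2>1.
\]
As $Y$ is non-decreasing and finite on $[t_0,T')$, it follows that $Y(t)\leq8+C(T'-t)^{-1/\theta}$. Therefore
\[
\int_{t_0}^{T'}(1+Y)\,dt\leq C(T-t_0)^{1-\frac1\theta},
\]
with $C$ independent of $R$ and $C_*$. We fix $t_0$ so close to $T$ that this gives $\eps\geq\frac34R^{-2}$ on $[t_0,T')$.\medskip

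\noindent\textbf{Step 4 (No first zero).} Suppose that $T'<T$. By Step 3, $F(\cdot,T')\geq0$ has a zero. At this point $u\geq1$ and $\partial_tF\leq0$. All quantities below are evaluated there. Put $\lambda:=(1+g)\eps u^g$. By \eqref{lift},
\[
\partial_tF=u^{m-1}\big[(m-m_G)\eps u^{1+g}-mR^{-2}\big]+C_*(1+Y)\eps u^{1+g}+\int_0^\infty\mathcal B_\sigma\,\nu(d\sigma),
\]
where
\[
\mathcal B_\sigma:=\widetilde P_\sigma\phi-\phi-\lambda(P_\sigma u-u)=(1-2\sigma\lambda)\widetilde P_\sigma\phi-\phi-\lambda(\widetilde P_\sigma u-u).
\]
Let $\sigma\leq1/(4\lambda)$ and $\rho:=\widetilde P_\sigma u/u$. Since $F\geq0$, Jensen's inequality gives $\widetilde P_\sigma\phi\geq\eps(\rho u)^{1+g}-R^{-2}$. Minimizing over $\rho\geq0$, we find
\begin{align*}
\mathcal B_\sigma&\geq\eps u^{1+g}\big[(1-2\sigma\lambda)\rho^{1+g}-(1+g)\rho+g\big]\\
&\geq g\,\eps u^{1+g}\big[1-(1-2\sigma\lambda)^{-1/g}\big]\geq-C\sigma\lambda\,\eps u^{1+g}.
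\end{align*}
For $\sigma>1/(4\lambda)$ we use $\widetilde P_\sigma\phi\geq0$, $\phi\leq\lambda u$ and \eqref{mass}, which give
\[
\mathcal B_\sigma\geq-\lambda P_\sigma u\geq-\lambda\big(4+C\sigma^{-\frac N2}R^NY\big).
\]
Now $\lambda\leq CR^{-2}u^g$ and $g(s+N/2)<1$. Since $u\geq1$ and $R\geq1$, it follows that
\[
\int_0^\infty\mathcal B_\sigma\,\nu(d\sigma)\geq-C\eps u^{1+g}\big(\lambda^s+u^{-1}\lambda^{s+\frac N2}R^NY\big)\geq-C\eps u^{1+g}(u^{gs}+Y).
\]
Using also $R^{-2}\leq2\eps$, we arrive at
\[
\frac{\partial_tF}{\eps u^{1+g}}\geq(m-m_G)u^{m-1}-2mu^{m-2-g}-Cu^{gs}-CY+C_*(1+Y).
\]
Because $m>m_G$, the sum of the first three terms is bounded below for $u\geq1$. So the right-hand side is positive for a suitable $C_*=C_*(N,s,m)$, which is a contradiction. Hence $T'=T$, and \eqref{point} proves (b).\qed

\section{Appendix}

It remains to prove Lemmas \ref{reg} and \ref{LY}.

\begin{proof}[\bf Proof of Lemma \protect\ref{reg}]
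Let $\rho:=S(1)u(0)$, so that $0<\rho\leq K$. We have
\[
S(t)u(0)\leq u(t)\leq e^{tK^{m-1}}S(t)u(0).
\]
By \eqref{kernel}, $u(t)\approx\rho$ for $t_0/2\leq t\leq t_1$. For the same reason, $S(t)\rho\leq C\rho$ for $0\leq t\leq\max\{1,t_1\}$, and $\rho(x)\approx\rho(x')$ for $|x-x'|\leq2$. For $r\geq0$ set
\[
\|z\|_{(r)}:=\sup_{x\in\RR^N}\rho(x)^{-1}\|z\|_{C^r(B(x,1))}.
\]
We claim that, for $0<t\leq t_1$ and $r'>r$ with $r'$ not an integer,
\begin{equation}\label{smooth}
\|S(t)z\|_{(r')}\leq Ct^{-\frac{r'-r}{2s}}\|z\|_{(r)}.
\end{equation}
Derivatives commute with $S(t)$, so we may assume that $r<1$ and $\|z\|_{(r)}=1$. Let $z_1$ be the mollification of $z$ at the scale $l=\min\{1,t^{1/2s}\}$. Then $|z-z_1|\leq Cl^r\rho$ and $|D^jz_1|\leq Cl^{r-j}\rho$ for $j\geq1$. By \eqref{kernel}, $|D^jS(t)z|\leq Cl^{r-j}\rho$ for $j\geq1$. Also $\|S(t)z\|_{(r)}\leq C$, since $S(t)\rho\leq C\rho$. Interpolation on each unit ball gives \eqref{smooth}.

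Where $u\approx\rho$, a bound for $\|u\|_{(r)}$ gives a bound for $\|u^m\|_{(r)}$. Fix an irrational $\theta\in(0,2s)$. Then $t^{-\theta/2s}$ is integrable at $0$. By Duhamel's formula and \eqref{smooth}, a bound for $\|u\|_{(n\theta)}$ on $[t',t_1]$, with $t'\geq t_0/2$, gives a bound for $\|u\|_{((n+1)\theta)}$ on $[t'',t_1]$ for every $t''>t'$. By induction, all the norms $\|u(t)\|_{(r)}$ are bounded on $[t_0,t_1]$.

Finally, $\int_{|h|>1}\rho(x+h)|h|^{-N-2s}dh\leq CS(1)\rho(x)\leq C\rho(x)$. Hence
\begin{equation}\label{Abound}
\|Az\|_{(j)}\leq C\|z\|_{(j+2)},\qquad j=0,1,2,\dots
\end{equation}
So Duhamel's formula can be differentiated in time. The equation holds pointwise, and it yields the bounds for the time derivatives.
\end{proof}

\begin{proof}[\bf Proof of Lemma \protect\ref{LY}]
We first consider the linear flow. Let $z>0$ be smooth and bounded, with bounded derivatives. Assume that $z=e^{-k|x|^2/2}\Psi$, where $k\geq0$ and $\Psi$ is log-convex. Put $q_\sigma:=(1+2\sigma k)^{-1}$. Completing the square, we get
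\[
P_\sigma z(x)=q_\sigma^{N/2}e^{-kq_\sigma|x|^2/2}(P_{\sigma q_\sigma}\Psi)(q_\sigma x).
\]
Averages of log-convex functions are log-convex, so $-D^2\log P_\sigma z\leq kq_\sigma$. It follows that
\[
\partial_\sigma\log P_\sigma z\geq\Delta\log P_\sigma z\geq-Nkq_\sigma.
\]
In other words, $q_\sigma^{-N/2}P_\sigma z(x)$ is non-decreasing in $\sigma$.

For $n,h>0$ define
\begin{align*}
E_n:=\int_0^\infty q_\sigma^n\,\mu_h(d\sigma)&=\frac1{\Gamma(n)}\int_0^\infty\lambda^{n-1}e^{-\lambda-h(2k\lambda)^s}d\lambda\\
&=1-h(2k)^s\frac{\Gamma(n+s)}{\Gamma(n)}+O(h^2).
\end{align*}
With $a=(2k)^s\Gamma(\frac N2+s)/\Gamma(\frac N2)$, the monotonicity above and \eqref{sub} give
\begin{equation}\label{lin1}
S(h)z\geq E_{N/2}\,z=\big(1-ha+O(h^2)\big)z.
\end{equation}
Next, we have
\begin{equation}\label{lin2}
-\partial_{ee}\log S(h)z\leq k\,\frac{\int q_\sigma P_\sigma z\,\mu_h(d\sigma)}{\int P_\sigma z\,\mu_h(d\sigma)}\leq k\,\frac{E_{N/2+1}}{E_{N/2}}=k\Big(1-\frac{2s}Nha+O(h^2)\Big).
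\end{equation}
The first inequality follows from \eqref{sub} and the Cauchy--Schwarz inequality. The second is Chebyshev's integral inequality for the measure $q_\sigma^{N/2}\mu_h(d\sigma)$, applied to the non-increasing function $q_\sigma$ and the non-decreasing function $q_\sigma^{-N/2}P_\sigma z(x)$. The error terms are uniform for bounded $k$.

We return to the solution $u$. Fix $t$ and let $z:=u(t)+hu(t)^m$. Then $\log z=\Phi(\log u(t))$, where $\Phi(f)=f+\log(1+he^{(m-1)f})$ is convex. On the range of $\log u(t)$ we have $0<\Phi'\leq1+(m-1)hV(t)$. Hence
\[
-D^2\log z\leq\big(1+(m-1)hV(t)\big)k(t).
\]
By Duhamel's formula, Lemma \ref{reg} and \eqref{Abound},
\[
\|u(t+h)-S(h)z\|_{(2)}=O(h^2).
\]
Both functions are comparable with $\rho$ and bounded in $\|\cdot\|_{(2)}$. So the Hessians of their logarithms differ by $O(h^2)$, uniformly in $x$. Thus \eqref{lin2} gives
\[
k(t+h)\leq k(t)\Big(1+(m-1)hV(t)-\frac{2s}Nha(t)\Big)+O(h^2).
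\]
Similarly, \eqref{lin1} and $\|S(h)z\|_\infty\leq\|z\|_\infty$ give
\[
1+h\big(V(t)-a(t)\big)-O(h^2)\leq\frac{\|u(t+h)\|_\infty}{\|u(t)\|_\infty}\leq1+hV(t)+O(h^2).
\]
Letting $h\downarrow0$ proves \eqref{ode}. Finally, \eqref{ode} yields $(k/V)'\leq(m-m_F)\,a\,k/V$, which gives the last assertion.
\end{proof}

\end{document}
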